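\documentclass[10pt]{amsart}
\usepackage{times,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{{\rm d}}
\newcommand{\T}{\mathcal T}
\newcommand{\Sm}{\mathcal S}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathcal R}
\newcommand{\E}{\mathcal E}
\newcommand{\TT}{\mathbb T}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fH}{\mathfrak H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\bis}{bis}
\DeclareMathOperator{\refine}{refine}
\DeclareMathOperator{\curl}{curl}
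\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Instance Optimality of AMFEM for the Hodge Laplacian]{Instance Optimality of Adaptive Mixed Finite Element Methods for the Hodge Laplacian Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adaptive mixed finite element methods for the Hodge Laplacian equation are shown to be instance optimal: up to constant factors, every generated mesh is as accurate as the best bisection mesh of its size. This holds in every dimension, for every D\"orfler parameter in $(0,1)$, for mixed boundary conditions, and with no restriction on the initial mesh size. In the energy seminorm on any domain, and in the natural norm on domains without harmonic forms, the result is proved for the standard loop with one marking, which also converges linearly. When harmonic forms are present, a method alternating between two standard loops is instance optimal for the natural norm error bound of Arnold, Falk, and Winther. An example shows that no choice of meshes can remove the harmonic term from this bound.
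\end{abstract}

\maketitle

\section{Introduction}

This paper compares the meshes generated by adaptive mixed finite element methods (AMFEM) for the Hodge Laplacian equation with the best meshes of the same size. We work in the finite element exterior calculus of Arnold, Falk, and Winther~\cite{AFW06,AFW10}.

Fix $0\le k\le n$ and a segment
$$
V^{k-1}\stackrel{\dd}{\longrightarrow}V^k\stackrel{\dd}{\longrightarrow}V^{k+1}
$$
of the de Rham complex on a Lipschitz polyhedron $\Omega\subset\mathbb R^n$, with space of harmonic $k$-forms $\fH$. One example is $H_0^1\to H_0(\curl)\to H_0(\dv)$, for which $\fH\ne\{0\}$ if $\Omega$ has a cavity. Given $f$, the mixed problem asks for $(\sigma,u,p)\in V^{k-1}\times V^k\times\fH$ with
\begin{equation}\label{mixed}
\left\{\begin{aligned}
\ip{\sigma}{\tau}-\ip{u}{\dd\tau}&=0&&\text{for all }\tau\in V^{k-1},\\
\ip{\dd\sigma+p}{v}+\ip{\dd u}{\dd v}&=\ip fv&&\text{for all }v\in V^k,\\
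\ip uq&=0&&\text{for all }q\in\fH.
\end{aligned}\right.
\end{equation}
On a mesh $\T$, the approximation $(\sigma_\T,u_\T,p_\T)$ solves the same equations in finite element spaces $V^{k-1}_\T$, $V^k_\T$ and the discrete harmonic space $\fH_\T$. Its errors in the energy seminorm and in the natural norm are
\begin{align*}
e_{\rm en}(\T)&=\|\dd(\sigma-\sigma_\T)\|+\|\dd(u-u_\T)\|+\|p-p_\T\|,\\
e_{\rm nat}(\T)&=\|\sigma-\sigma_\T\|_V+\|u-u_\T\|_V+\|p-p_\T\|.
\end{align*}

The meshes $\T_l$ come from the loop
$$
\text{SOLVE}\to\text{ESTIMATE}\to\text{MARK}\to\text{REFINE},
$$
where MARK selects a smallest set of elements carrying a fraction $\theta$ of the squared estimator~\cite{Dorfler}. Let $\TT$ be the set of conforming bisection refinements of an initial mesh $\T_0$, and let $|\T|=\#\T-\#\T_0$. A method is \emph{instance optimal} for an error quantity $\Theta$ if, with $C$ independent of $f$,
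\begin{equation}\label{IO}
\Theta(\T_l)\le C\,\Theta(\T')\quad\text{for all $l$ and all $\T'\in\TT$ with }C|\T'|\le|\T_l|.
\end{equation}
This implies rate optimality: every algebraic rate attainable on $\TT$ is attained by the method.

Rate optimality of D\"orfler marking with small $\theta$ is due to Stevenson~\cite{St07} and Casc\'on, Kreuzer, Nochetto, and Siebert~\cite{CKNS}; see also~\cite{BDD,Axioms}. Feischl~\cite{Feischl} extended the theory to inf-sup stable problems. Diening and Storn~\cite{DS} recently obtained optimal convergence of adaptive finite elements for every $\theta<1$. Instance optimality was proved by Diening, Kreuzer, and Stevenson~\cite{DKS} for the Poisson equation in two dimensions, with a modified maximum marking; see~\cite{KS,IP} for extensions. For maximum marking in arbitrary dimension, Li~\cite{Li26} proves rate optimality. We know of no earlier instance optimality theorem for D\"orfler marking.

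For the Hodge Laplacian, Demlow and Hirani~\cite{DH} constructed residual estimators for $e_{\rm nat}$. Chen and Wu~\cite{CW} proved linear convergence of $e_{\rm en}$ from any initial mesh when $\fH=\{0\}$. They use a second marking, which prevented a proof of optimality. On general domains, Li~\cite{Li19} proved convergence of $e_{\rm en}+\|\sigma-\sigma_\T\|$ with three markings, and rate optimality of another method for $\sigma$ alone. In~\cite{Li21} he proved rate optimality for $e_{\rm nat}$ under the assumption $\fH=\{0\}$. Demlow~\cite{Demlow} proved rate optimality for the computation of the harmonic forms themselves.

Our first contribution is Theorem~\ref{thm:standard}. For every $\theta\in(0,1)$, the standard loop with one marking converges linearly and satisfies \eqref{IO} with $\Theta=e_{\rm en}+\osc$ on every domain, and with $\Theta=e_{\rm nat}+\osc$ if $\fH=\{0\}$. Here $\osc$ is the data oscillation. The case $k=0$ is the usual adaptive method for the Poisson equation, in any dimension.

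Our second contribution concerns the natural norm when $\fH\neq\{0\}$. The a priori estimate of \cite[Theorem 3.9]{AFW10} then reads $e_{\rm nat}\lesssim E+\gamma\beta$. Here $E$ is the best approximation error of $(\sigma,u,p)$, $\gamma$ is that of the harmonic forms, and $\beta$ is that of the exact part of $u$. We show that a computable estimator is equivalent to
\begin{equation}\label{calE}
\E(\T)=E(\T)+\gamma(\T)\beta(\T)+\osc(\T).
\end{equation}
We then give a method that is instance optimal for $\E$, again for every $\theta\in(0,1)$ (Theorem~\ref{thm:harmonic}). One would like to delete $\gamma\beta$ from this result, but that is impossible. In Theorem~\ref{thm:example} the exact solution belongs to the coarsest finite element space, and yet in three dimensions $e_{\rm nat}(\T)\gtrsim(\#\T)^{-4/3}$ on all meshes.

The proofs rest on two arguments. First, the elements marked in one step are charged to those bisections of $\T'$ which the method performs within a bounded number of later steps. This uses the lattice of meshes, as in~\cite{DKS}, and the localization of best approximation errors that goes back to Veeser~\cite{Veeser}. The charging was suggested by the analysis of orthogonal matching pursuit~\cite{Zhang,CDD17}. Second, to reach every $\theta<1$, we show that a local source changes the indicators only near its own position and scale. The estimates are summed by a Schur test, as for wavelet methods~\cite{CDD01}. We use Feischl's quasi-orthogonality throughout.

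As in~\cite{CW,DH}, we assume that $f$ is piecewise $H^1$ on $\T_0$. We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if also $B\lesssim A$. Constants may depend on the domain, the boundary conditions, $\T_0$, the polynomial degrees and the marking parameters. They never depend on $f$, on the current mesh, or on the weight $w$ introduced below.

Section 2 collects facts about forms and meshes. Section 3 rewrites the problem as conforming systems and recalls quasi-orthogonality. Section 4 treats the estimators and their locality, and Section 5 proves the main theorems. Section 6 contains the examples.

\section{Preliminaries}

\subsection{de Rham Complexes and Regular Decompositions}
Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz polyhedron with conforming triangulation $\T_0$. Essential boundary conditions are imposed on a relatively open set $\Gamma\subset\partial\Omega$ whose closure is a union of faces of $\T_0$. We assume that $\Gamma$ has a Lipschitz relative boundary, so that $(\Omega,\Gamma)$ is a strong Lipschitz pair in the sense of~\cite{PS}. The cases $\Gamma=\emptyset$ and $\Gamma=\partial\Omega$ are included.

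We write $\ip\cdot\cdot$ and $\|\cdot\|$ for the $L^2$ product and norm, and $\|v\|_V^2=\|v\|^2+\|\dd v\|^2$. Let $V^j$ and $H^1_\Gamma\Lambda^j$ be the closures, in the $V$-norm and the $H^1$-norm, of the smooth $j$-forms vanishing near $\overline\Gamma$. Forms of degree outside $[0,n]$ are zero. The coderivative, Hodge star and trace are $\delta$, $\star$ and $\tr$. Set
$$
\fZ^j=\{v\in V^j:\dd v=0\},\qquad \fB^j=\dd V^{j-1},\qquad \fH^j=\fZ^j\cap(\fB^j)^\perp .
$$
The $L^2$ projections onto these spaces are $Z$, $B$ and $H$. An omitted degree is $k$ or is clear from the context.

\begin{lemma}[Regular Decomposition~\cite{PS}]\label{lem:reg}
The space $\fB^j$ is closed and $\dim\fH^j<\infty$. Every $v\in V^j$ can be written as $v=\dd\phi+z$ with $\phi\in H^1_\Gamma\Lambda^{j-1}$, $z\in H^1_\Gamma\Lambda^j$ and $\|\phi\|_{H^1}+\|z\|_{H^1}\lesssim\|v\|_V$.
\end{lemma}

\subsection{Bisection Meshes}
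We use newest vertex bisection and assume the matching condition of~\cite{St08} for the labelling of $\T_0$. It can always be arranged by one preliminary subdivision and does not restrict the mesh size. Let $h_K=|K|^{1/n}$, and let $\gen K$ be the number of bisections leading to $K$. Let $\bis\T$ be the set of simplices bisected on the way from $\T_0$ to $\T$, so that $|\T|=\#\bis\T$. We write $\T\le\Sm$ if $\Sm$ refines $\T$. The following facts are known.

\begin{itemize}
\item[(M1)] The meshes in $\TT$ are uniformly shape regular and $h_K\approx2^{-\gen K/n}$. Touching elements of a mesh differ in generation by at most a constant $c_0$.
\item[(M2)] For $\T,\T'\in\TT$ there are $\T\vee\T'$ and $\T\wedge\T'$ in $\TT$ whose bisected sets are $\bis\T\cup\bis\T'$ and $\bis\T\cap\bis\T'$; see~\cite{CKNS,DKS,DGS}. Every element of $\T\wedge\T'$ belongs to $\T$ or to $\T'$.
\item[(M3)] For $\M\subset\T$ there is a coarsest mesh $\refine(\T,\M)\ge\T$ in which all elements of $\M$ are bisected. For each new element $K'$ there is $K\in\M$ with $\gen K'\le\gen K+1$ and $\dist(K',K)\lesssim h_{K'}$ \cite[Theorems 5.1 and 5.2]{St08}.
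\item[(M4)] If $\T$ is obtained from $\T_0$ by calls of $\refine$ with $N$ marked elements in total, then $|\T|\lesssim N$ (\cite{BDD}, \cite[Theorem 6.1]{St08}).
\end{itemize}

\subsection{Finite Element Spaces and Commuting Projections}
Fix one of the finite element de Rham complexes of \cite[Section 5]{AFW10}, built from the spaces $\mathcal P_s\Lambda^j$ and $\mathcal P_s^-\Lambda^j$ with $s\le r$. Let $V^j(K)$ be its shape functions and $V^j_\T\subset V^j$ its global spaces. A subscript $\T$ denotes the discrete version of a space or projection above. The continuous level is written $\infty$, with $\T\le\infty$, $\T\cap\infty=\emptyset$, and the subscript $\infty$ omitted. The inclusions $V_\T\subset V$ induce isomorphisms in cohomology~\cite{AFW10,Licht}. Hence
\begin{equation}\label{cohom}
\fZ_\Sm=\fZ_\T+\fB_\Sm\quad\text{and}\quad\dim\fH_\Sm=\dim\fH_\T\qquad(\T\le\Sm\le\infty).
\end{equation}
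Define
$$
\tn\psi_\T^2=\sum_{K\in\T}\big(h_K^{-2}\|\psi\|_K^2+h_K^{-1}\|\tr\psi\|_{\partial K}^2\big).
$$

\begin{lemma}[Commuting Projections]\label{lem:pi}
There are uniformly $L^2$-bounded projections $\pi_\T:L^2\Lambda^j\to V^j_\T$ which commute with $\dd$ on $V^j$ and satisfy $\tn{z-\pi_\T z}_\T\lesssim\|z\|_{H^1}$ for $z\in H^1_\Gamma\Lambda^j$.
\end{lemma}
\begin{proof}
Let $\omega_K$ be the union of the elements touching $K$. For each $\varepsilon>0$, the smoothed interpolants of~\cite{ChW}, and of~\cite{Licht} for mixed conditions, are linear maps $R:L^2\Lambda^j\to V_\T^j$ commuting with $\dd$ such that
$$
\|Rv\|_K\le C_\varepsilon\|v\|_{\omega_K}\quad(v\in L^2\Lambda^j),\qquad
\|v-Rv\|_K\le\varepsilon\|v\|_{\omega_K}\quad(v\in V_\T^j).
$$
By (M1), these bounds can be summed both in $\|\cdot\|$ and in $\|h^{-1}\cdot\|$, where $h|_K=h_K$. For small $\varepsilon$, a Neumann series shows that $\pi_\T=(R|_{V_\T})^{-1}R$ is bounded in both norms.

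Apply the piecewise linear Scott--Zhang interpolant to each coefficient of $z$, preserving the zero values on $\Gamma$. Then interpolate canonically into the Whitney forms. This gives $z_1\in V^j_\T$ with $\tn{z-z_1}_\T\lesssim\|z\|_{H^1}$. Now $z-\pi_\T z=(z-z_1)-\pi_\T(z-z_1)$. The last term is bounded by an inverse inequality and the weighted stability of $\pi_\T$.
\end{proof}

We put $\pi_\infty={\rm id}$. As usual~\cite{AFW10}, the lemma implies that $\bigcup_\T V^j_\T$ is dense in $V^j$, and it yields the Poincar\'e inequality
\begin{equation}\label{poincare}
\|v-Z_\Sm v\|\lesssim\|\dd v\|\qquad(v\in V^j_\Sm,\ \Sm\le\infty).
\end{equation}

\begin{lemma}[Local Decomposition]\label{lem:dec}
Let $\T\in\TT$, $\T\le\Sm\le\infty$ and $v\in V^j_\Sm$. Then $v=v_\T+\dd\phi+z$, where $v_\T\in V_\T^j$, the forms $\phi\in V_\Sm^{j-1}$ and $z\in V^j_\Sm$ are piecewise $H^1$ and vanish on all elements of $\T\cap\Sm$, and
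$$
\tn\phi_\T+\tn z_\T\lesssim\|v\|_V .
$$
If $v$ lies in $\fB_\Sm^j$ or $\fZ_\Sm^j$, one can take $z=0$ and $v_\T$ in $\fB_\T^j$ or $\fZ_\T^j$, respectively.
\end{lemma}
\begin{proof}
Write $v=\dd\phi_0+z_0$ by Lemma~\ref{lem:reg}, and put $\phi_1=(\pi_\Sm-\pi_\T)\phi_0$ and $z_1=(\pi_\Sm-\pi_\T)z_0$. Then $v=\pi_\T v+\dd\phi_1+z_1$. For $\Sm\in\TT$ we have $\tn\cdot_\T\le\tn\cdot_\Sm$. So Lemma~\ref{lem:pi} gives the required bound for $\phi_1$ and $z_1$.

For $\psi\in\{\phi_1,z_1\}$ define $\psi^c\in V_\T$ as follows. Its degrees of freedom equal those of $\psi$ on the subsimplices of elements of $\T\cap\Sm$, and all others are zero. Then $\psi^c=\psi$ on these elements, and scaling gives $\tn{\psi^c}_\T\lesssim\|h^{-1}\psi\|$. Take $\phi=\phi_1-\phi_1^c$ and $z=z_1-z_1^c$.

If $v\in\fB^j_\Sm$, use \eqref{poincare} to write $v=\dd\tau$ with $\|\tau\|_V\lesssim\|v\|$, and decompose $\tau$. If $v\in\fZ^j_\Sm$, then $v-\pi_\T v\in\fB^j_\Sm$ by \eqref{cohom}.
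\end{proof}

Results of the next type are found in~\cite{Veeser,GHL}. We include a proof in the form needed here.

\begin{lemma}[Localization of Best Approximation]\label{lem:loc}
For $v\in V^j$ and $\T\in\TT$,
$$
\|v-\pi_\T v\|_V^2\lesssim\sum_{K\in\T}\min_{P\in V^j(K)}\big(\|v-P\|_K^2+\|\dd(v-P)\|_K^2\big)\le\dist_V(v,V^j_\T)^2.
$$
\end{lemma}
\begin{proof}
The second inequality is clear. Let $P$ be the broken form made of the local minimizers, and apply $\dd$ to it elementwise. Let $e$ be an interior face or a face in $\overline\Gamma$, let $\omega_e$ be its patch, and let $[\tr P]$ be the jump, or the trace if $e\subset\overline\Gamma$. Let $\chi$ be the face bubble times a polynomial extension of the Hodge dual of $[\tr P]$ on $e$. Since $v\in V^j$, we have $\int_{\omega_e}\dd(v\wedge\chi)=0$. Stokes' formula for $(P-v)\wedge\chi$ and scaling therefore give
$$
h_e^{1/2}\|[\tr P]\|_e\lesssim\|v-P\|_{\omega_e}+h_e\|\dd(v-P)\|_{\omega_e},\qquad h_e=\operatorname{diam}e.
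$$

Define $v_\T\in V^j_\T$ by taking the degrees of freedom on each subsimplex from one adjacent element, and zero on $\overline\Gamma$. Since $\Omega$ is Lipschitz, the elements containing a subsimplex are connected through faces containing it. Each subsimplex in $\overline\Gamma$ lies in a face in $\overline\Gamma$. Hence $\|P-v_\T\|^2\lesssim\sum_eh_e\|[\tr P]\|_e^2$, and
$$
\|v-\pi_\T v\|\lesssim\|v-v_\T\|\lesssim\|v-P\|+\|\dd(v-P)\|.
$$
The same argument for $\dd v$ and $\dd P$ gives $\|\dd v-\pi_\T\dd v\|\lesssim\|\dd(v-P)\|$.
\end{proof}

\subsection{Harmonic Forms}
Let $\{q_{i,0}\}$ be an orthonormal basis of $\fH^k_{\T_0}$. Put $q_{i,\Sm}=q_{i,0}-B_\Sm q_{i,0}\in\fH_\Sm$ and $q_i=q_{i,\infty}$. By \eqref{cohom} the $q_i$ form a basis of $\fH$, and $Hq_{i,\Sm}=q_i$. Thus, for real coefficients $c=(c_i)$,
\begin{equation}\label{basis}
|c|\lesssim\Big\|H\sum_ic_iq_{i,\Sm}\Big\|\le\Big\|\sum_ic_iq_{i,\Sm}\Big\|\le|c|.
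\end{equation}
So $\{q_{i,\Sm}\}$ is a uniformly stable basis of $\fH_\Sm$, and $H:\fH_\Sm\to\fH$ has a uniformly bounded inverse. The quantities in \eqref{calE} are
\begin{gather*}
E(\T)=\dist_V(\sigma,V_\T^{k-1})+\dist_V(u,V^k_\T)+\dist(p,\fZ_\T),\\
\gamma(\T)^2=\sum_i\|q_i-q_{i,\T}\|^2=\sum_i\dist(Bq_{i,0},\fB_\T)^2,\qquad \beta(\T)=\dist(Bu,\fB_\T).
\end{gather*}
None of them increases under refinement, and $\gamma\lesssim1$.

\section{Quasi-Orthogonality}

The spaces $\fH_\T$ are not nested, so the discretization of \eqref{mixed} is not a conforming Galerkin method. We relate it to systems that are.

\subsection{Conforming Systems}
Let $X$ be a finite product of spaces $V^j$, $\fZ^j$, $\fB^j$, each with the $V$-norm. Let $Y$ be another such product, possibly with one further factor $\fH$. The spaces $X_\T$ and $Y_\T$ arise by discretizing each factor, except that the factor $\fH$ is kept.

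Let $a(v,z)$ be a linear combination, with coefficients in $[-1,1]$, of $L^2$ products between a component of $v$ or $\dd v$ and a component of $z$ or $\dd z$. Products of the $\fH$-component with an exterior derivative vanish and are omitted. Let $F(z)$ be a sum of $L^2$ products of components of $z$ with forms that are piecewise $H^1$ on $\T_0$.

We call this a \emph{stable system} if some $U\in X$ satisfies $a(U,\cdot)=F$ on $Y$, if $\dim X_\T=\dim Y_\T$ for all $\T\in\TT$, and if
\begin{equation}\label{infsup}
\|v\|_X\lesssim\sup_{0\ne z\in Y_\Sm}\frac{a(v,z)}{\|z\|_Y}\qquad(v\in X_\Sm,\ \Sm\le\infty).
\end{equation}
Its Galerkin solution $U_\T$ then satisfies C\'ea's estimate. On each mesh the transposed form satisfies \eqref{infsup} with the same constant. For a general stable system, constants may also depend on this constant and on the number of factors.

We need three systems. System (En) has the unknown $(b,p,\omega)\in\fB^k\times\fZ^k\times\fB^{k+1}$ and the test function $(v,\xi)\in V^k\times\fB^k$:
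\begin{equation}\tag{En}
\ip{b+p}v+\ip\omega{\dd v}+\ip p\xi=\ip fv.
\end{equation}
Its solution is $(\dd\sigma,p,\dd u)$, and its Galerkin solution is $(\dd\sigma_\T,p_\T,\dd u_\T)$.

For $0\le w\le1$, system (Nat$_w$) has the unknown $(\sigma,u,p,x)\in V^{k-1}\times V^k\times\fZ^k\times\fB^k$ and the test function $(\tau,v,\xi,\zeta,q)\in V^{k-1}\times V^k\times\fB^k\times\fB^k\times\fH$:
\begin{equation}\tag{Nat$_w$}
\begin{aligned}
\ip\sigma\tau-\ip u{\dd\tau}&+\ip{\dd\sigma+p}v+\ip{\dd u}{\dd v}\\
&+\ip p\xi+\ip{x-wu}\zeta+\ip uq=\ip fv.
\end{aligned}
\end{equation}
Its solution is $(\sigma,u,p,wBu)$. Its Galerkin solution is $(\sigma_\T,\tilde u_\T,p_\T,wB_\T u_\T)$, where
\begin{equation}\label{utilde}
\tilde u_\T=u_\T+c_\T,\qquad c_\T\in\fH_\T,\qquad H\tilde u_\T=0.
\end{equation}
By \eqref{basis}, these conditions determine $c_\T$.

System (Har) has unknowns $b_i\in\fB^k$ and test functions $\xi_i\in\fB^k$:
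\begin{equation}\tag{Har}
\sum_i\ip{b_i}{\xi_i}=\sum_i\ip{q_{i,0}}{\xi_i}.
\end{equation}
Its Galerkin solution is $(q_{i,0}-q_{i,\T})_i$, with error $\gamma(\T)$.

\begin{lemma}[Stability]
These three systems are stable, uniformly in $w\in[0,1]$.
\end{lemma}
\begin{proof}
The dimensions agree by \eqref{cohom} and the rank theorem, and (Har) is coercive. Let $A$ denote the supremum in \eqref{infsup}.

In (En), testing with $v=b+p$ and with $\xi=B_\Sm p$ gives $\|b+p\|\le A$ and $\|B_\Sm p\|\le A$. Since $b=B_\Sm(b+p)-B_\Sm p$, this bounds $b$ and $p$. Testing with $v\perp\fZ_\Sm$ such that $\dd v=\omega$ bounds $\omega$, by \eqref{poincare}.

In (Nat$_w$), the same tests bound $\dd\sigma$, $p$ and $\dd u$. The test $\tau=Z_\Sm\sigma$ and \eqref{poincare} then bound $\sigma$. Next choose $\tau$ with $\dd\tau=B_\Sm u$ and $\|\tau\|_V\lesssim\|B_\Sm u\|$. This bounds $B_\Sm u$, and \eqref{poincare} gives $\|u-H_\Sm u\|\lesssim A$. The test $q=Hu$ and \eqref{basis} yield
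$$
\|H_\Sm u\|\lesssim\|HH_\Sm u\|\le\|Hu\|+\|u-H_\Sm u\|\lesssim A.
$$
Finally, $\zeta=x$ bounds $x$.
\end{proof}

\subsection{Linear Decay}
We use the following theorem of Feischl~\cite{Feischl}; another proof is given in~\cite{Gantumur}. It holds for every bounded bilinear form that is uniformly inf-sup stable on nested pairs of spaces of equal finite dimension.

\begin{lemma}[Quasi-Orthogonality~\cite{Feischl}]\label{lem:qo}
There is $\nu\in(0,1]$ with the following property. Let $\C_0\le\dots\le\C_N$ be meshes, let $W_N\in X_{\C_N}$, and let $W_j\in X_{\C_j}$ be its Galerkin projections. Then
$$
\sum_{j=0}^{N-1}\|W_{j+1}-W_j\|_X^2\lesssim N^{1-\nu}\|W_N-W_0\|_X^2 .
$$
The exponent and the constant depend only on the continuity and inf-sup constants.
\end{lemma}

\begin{lemma}[Linear Decay]\label{lem:decay}
Let $\C_0\le\C_1\le\dots\le\Sm\le\infty$, let $W\in X_\Sm$, and let $W_j\in X_{\C_j}$ be its Galerkin projections. Suppose that $0<\alpha<1$ and that the numbers $a_j\ge0$ satisfy
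$$
\|W-W_j\|_X\le Ca_j,\qquad a_{j+1}\le\alpha a_j+C\|W_{j+1}-W_j\|_X .
$$
Then $a_{j+m}\le C'\varrho^ma_j$, where $C'$ and $\varrho<1$ depend only on $C$, $\alpha$ and the constants of the system. The same holds for the transposed form if $\Sm\in\TT$.
\end{lemma}
\begin{proof}
By C\'ea's estimate, $\|W-W_i\|_X\lesssim a_j$ for $i\ge j$. Iterating the second hypothesis gives $a_i\lesssim a_j$ for $i\ge j$. Young's inequality gives $a_{i+1}^2\le\alpha a_i^2+C^2(1-\alpha)^{-1}\|W_{i+1}-W_i\|_X^2$. Summing and using Lemma~\ref{lem:qo}, we find
$$
Na_{j+N}^2\lesssim\sum_{i=j}^{j+N}a_i^2\lesssim N^{1-\nu}a_j^2 .
$$
Thus $a_{j+N}\le a_j/2$ for a fixed $N$, and the claim follows.
\end{proof}

\section{A Posteriori Error Estimates}

\subsection{Reliability and Efficiency}
For piecewise $H^1$ forms $g'$ and $g$ of degrees $j$ and $j+1$, put
$$
I_K(g',g)=\big(h_K(g'-\delta g)|_K,\ h_K^{1/2}[\tr\star g]|_{\partial K\setminus\overline\Gamma}\big).
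$$
Here $[\cdot]$ is the jump, or the trace on a boundary face. We write $|\cdot|$ and $(\cdot,\cdot)$ for the $L^2$ norm and product of such lists.

Fix a stable system, and let $G$ be $F$, or $a(v,\cdot)$ with $v\in X_\T$, or a difference of these. On each factor of $Y$, it has the form $z\mapsto\ip{g'}z-\ip g{\dd z}$, where the pair $(g',g)$ is read off from the definition of the system. The list $J_KG$ consists of
\begin{itemize}
\item $I_K(g',g)$ and $I_K(0,g')$ for each factor $V^j$;
\item $I_K(0,g')$ for each factor $\fZ^j$ or $\fB^j$.
\end{itemize}
The factor $\fH$ contributes nothing. We abbreviate $J_Kv=J_K(a(v,\cdot))$.

Exchanging $X$ and $Y$ defines $J_K^*z=J_K(a(\cdot,z))$ for $z\in Y_\T$. In that case $g'$ may contain a summand $q\in\fH$. Since $\ip q{\dd\phi}=0$, we keep this summand in $I_K(g',g)$ and delete it from $I_K(0,g')$. Both $J_Kv$ and $J_K^*z$ depend only on the values of their arguments on $K$ and its face neighbours.

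\begin{lemma}[Properties of the Indicators]\label{lem:J}
Let $\T\in\TT$ and $\T\le\Sm\le\infty$. The following statements hold, also with $X$ and $Y$ exchanged.
\begin{itemize}
\item[(i)] For $z\in Y_\Sm$ there are $z_\T\in Y_\T$ and lists $\lambda_K$ such that, for every $G$ as above,
$$
G(z-z_\T)=\sum_{K\in\T\setminus\Sm}(J_KG,\lambda_K),\qquad\sum_K|\lambda_K|^2\lesssim\|z\|_Y^2 .
$$
Moreover, $z-z_\T$ has no $\fH$-component and vanishes on the elements of $\T\cap\Sm$.
\item[(ii)] $\sum_{K\in\T}|J_Kv|^2\lesssim\|v\|_X^2$ for $v\in X_\T$.
\item[(iii)] If $G$ is kept fixed and $\T$ is replaced by $\Sm\in\TT$, then $J_KG$ is unchanged for $K\in\T\cap\Sm$. For $K\in\T\setminus\Sm$,
$$
\sum_{K'\in\Sm,\,K'\subset K}|J_{K'}G|^2\le2^{-1/n}|J_KG|^2 .
$$
\end{itemize}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:dec} to each component of $z$, and put the $\fH$-component into $z_\T$. For a remainder $\dd\phi+z'$ we have
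$$
G(\dd\phi+z')=\big(\ip{g'}{z'}-\ip g{\dd z'}\big)+\ip{g'}{\dd\phi}.
$$
Integrate by parts on each element. The traces of $z'$ and $\phi$ are single valued and vanish on $\Gamma$ and on the boundaries of unrefined elements. The two terms therefore become pairings of $I_K(g',g)$ and $I_K(0,g')$ with $(h_K^{-1}\psi,h_K^{-1/2}\tr\psi)$ for $\psi=z'$ and $\psi=\phi$. This holds up to signs, Hodge stars, and a factor $1/2$ on interior faces, and it proves (i).

Part (ii) follows from inverse inequalities and $h_K\lesssim1$. For (iii), note that the jumps vanish on new faces inside $K$ and that $h_{K'}\le2^{-1/n}h_K$.
\end{proof}

The indicators and the estimator of the system are
$$
\eta(\T,K)=|J_K(F-a(U_\T,\cdot))|,\qquad\eta^2(\T,\M)=\sum_{K\in\M}\eta^2(\T,K),\qquad\eta(\T)=\eta(\T,\T).
$$
Let $\osc(K)$ be the distance of $J_KF$ from the lists whose entries are polynomials of degree at most $r$ on $K$ and on each face. It depends only on $K$ and the data. Put $\osc^2(\T)=\sum_{K\in\T}\osc^2(K)$ and
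$$
\Theta(\T)=\dist_X(U,X_\T)+\osc(\T).
$$
The total error $\Theta$ does not increase under refinement.

\begin{theorem}[Reliability and Efficiency]\label{thm:rel}
For every stable system and $\T,\T'\in\TT$,
\begin{gather}
\eta(\T)\approx\|U-U_\T\|_X+\osc(\T)\approx\Theta(\T),\label{equiv}\\
\Theta(\T\wedge\T')\lesssim\Theta(\T)+\Theta(\T').\label{meet}
\end{gather}
\end{theorem}
\begin{proof}
Let $G=F-a(U_\T,\cdot)$, which vanishes on $Y_\T$. Lemma~\ref{lem:J}(i) with $\Sm=\infty$ and \eqref{infsup} give $\|U-U_\T\|_X\lesssim\eta(\T)$. Also $\osc(K)\le\eta(\T,K)$, because $J_KU_\T$ is polynomial.

Conversely, apply the usual bubble function argument \cite[Section 5]{DH} to the functionals $z\mapsto G(z)$ and $\phi\mapsto G(\dd\phi)$ on $H^1_\Gamma$ forms. It gives $\eta(\T)\lesssim\|G\|_{Y'}+\osc(\T)$. Continuity of $a$ and C\'ea's estimate complete the proof of \eqref{equiv}.

The projection $\pi_\T$ maps $\fZ^j$ to $\fZ^j_\T$ and $\fB^j$ to $\fB^j_\T$. Hence Lemma~\ref{lem:loc} gives $\Theta(\T)^2\approx\sum_{K\in\T}e(K)$, where $e(K)\ge0$ does not depend on $\T$. Now \eqref{meet} follows from (M2).
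\end{proof}

\subsection{Estimators for the Hodge Laplacian}
Put $f_\T=f-\dd\sigma_\T-p_\T$ and $y_\T=u_\T-B_\T u_\T$, and define
\begin{align*}
\eta_{\rm en}^2(\T,K)&=|I_K(f_\T,\dd u_\T)|^2+|I_K(0,f_\T)|^2+|I_K(0,p_\T)|^2,\\
\mu^2(\T,K)&=\sum_i|I_K(0,q_{i,\T})|^2,\qquad\epsilon^2(\T,K)=|I_K(0,y_\T)|^2,\\
\eta_w^2(\T,K)&=\eta_{\rm en}^2(\T,K)+|I_K(\sigma_\T,u_\T)|^2+|I_K(0,\sigma_\T)|^2+w^2\epsilon^2(\T,K).
\end{align*}
These are the residual terms of~\cite{DH}. If $\fH=\{0\}$, then $\eta_{\rm en}$ is the estimator of~\cite{CW}, with face terms weighted by $h_K$.

The estimator of (En) is $\eta_{\rm en}$. The estimator of (Har) is $\mu$, and its oscillation vanishes, so $\mu\approx\gamma$. Systems (En) and (Nat$_w$) have the same oscillation, which is the one in \eqref{calE}. Let $\tilde\eta_w$ and $\Theta_w$ be the estimator and the total error of (Nat$_w$). Then
$$
\tilde\eta_w\approx\Theta_w\approx E+w\beta+\osc .
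$$
The estimator $\tilde\eta_w$ involves the exact harmonic forms through \eqref{utilde}. The computable $\eta_w$ is the same expression with $u_\T$ in place of $\tilde u_\T$.

\begin{theorem}[Natural Norm Estimates]\label{thm:nat}
On every mesh $\T\in\TT$,
\begin{equation}\label{natest}
e_{\rm nat}\lesssim\E\approx\eta_0+\mu\epsilon .
\end{equation}
If $\gamma(\T)\lesssim w\le1$, then $\eta_w(\T)\approx\Theta_w(\T)$ and
\begin{equation}\label{perturb}
\Big(\sum_{K\in\T}|\eta_w(\T,K)-\tilde\eta_w(\T,K)|^2\Big)^{1/2}\lesssim\gamma(\T)\,\tilde\eta_w(\T).
\end{equation}
\end{theorem}
\begin{proof}
The form $q_{i,\T}-q_i$ lies in $\fB$ and is orthogonal to $\fB_\T$. Since $u\perp\fH$,
$$
\ip u{q_{i,\T}}=\ip{Bu-B_\T u}{q_{i,\T}-q_i},
$$
so $\|H_\T u\|\lesssim\gamma\beta$ by \eqref{basis}. We have $c_\T=H_\T\tilde u_\T$. C\'ea's estimate for (Nat$_0$) therefore gives $\|c_\T\|\lesssim E+\gamma\beta$, and then $e_{\rm nat}\lesssim E+\gamma\beta$.

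Next, $y_\T\perp\fZ_\T$. Lemma~\ref{lem:dec} and integration by parts show that $|\ip{y_\T}\xi|\lesssim\epsilon\|\xi\|$ for $\xi\in\fB$. Since $\ip{u_\T}{q_i}=\ip{y_\T}{q_i-q_{i,\T}}$ and $Hc_\T=-Hu_\T$, we also have $\|c_\T\|\lesssim\gamma\epsilon$.

Replacing $u_\T$ by $\tilde u_\T$ changes each indicator by at most
$$
\sqrt2\,|I_K(0,c_\T)|\lesssim\|c_\T\|\,\mu(\T,K).
$$
The first bound for $c_\T$ now gives \eqref{perturb} and $\eta_w\lesssim\tilde\eta_w$. The second gives $\tilde\eta_w\lesssim\eta_w+\gamma^2\epsilon\lesssim\eta_w$. Taking $w=\min\{1,\mu(\T)\}\approx\gamma(\T)$ completes the proof of \eqref{natest}.
\end{proof}

The upper bound in \eqref{natest} is the sharper one of~\cite{DH} without its additional term $\mu^2\|u_\T\|$.

\subsection{Locality of the Estimator}
We return to a general stable system. Let $\F,\G\subset\T$. For lists $\lambda=(\lambda_K)_{K\in\G}$, let $W\in X_\T$ solve
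\begin{equation}\label{source}
a(W,z)=\sum_{K\in\G}(J_K^*z,\lambda_K)\qquad\text{for all }z\in Y_\T.
\end{equation}
Let $M(\F,\G)$ be the $\ell^2$ operator norm of $\lambda\mapsto(J_KW)_{K\in\F}$. Lemma~\ref{lem:J}(ii) and \eqref{infsup} give $\|W\|_X\lesssim|\lambda|$ and $M(\F,\G)\lesssim1$.

Define $M^*$ in the same way for the transposed form. If $W'\in Y_\T$ solves $a(v,W')=\sum_{K\in\F}(J_Kv,\lambda'_K)$ for all $v\in X_\T$, then
$$
\sum_{K\in\F}(J_KW,\lambda_K')=a(W,W')=\sum_{K\in\G}(J_K^*W',\lambda_K).
$$
Consequently
\begin{equation}\label{transpose}
M(\F,\G)=M^*(\G,\F).
\end{equation}

\begin{lemma}[Off-Diagonal Decay]\label{lem:off}
There are $\varrho\in(0,1)$ and numbers $L_0\le L_1\le\cdots$, independent of $\T$, with the following property. Let $\G$ and $\F$ consist of elements of generation $i$ and $j$, respectively. Then $M(\F,\G)\lesssim\varrho^{|i-j|}$. If $\dist(K,K')>L_mh_K$ for all $K\in\F$ and $K'\in\G$, then $M(\F,\G)\lesssim\varrho^m$.
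\end{lemma}
\begin{proof}
Assume $\G\ne\emptyset$, and let $\G^+$ be the set of elements of $\T$ touching an element of $\G$. Starting from $\T_0$, repeatedly refine the elements that are strict ancestors of members of $\G^+$. By (M3), this ends with a mesh $\C_0\le\T$ containing $\G^+$. Put
$$
\C_{m+1}=\refine(\C_m,\C_m\setminus\T)\le\T .
$$
We claim that, for suitable $L_m$,
\begin{equation}\label{geom}
\gen K\le i+c_0+m,\qquad\dist\Big(K,\bigcup\G\Big)\le L_mh_K\qquad(K\in\C_m).
\end{equation}
Indeed, if $K'$ is created by marking $K$, then (M3) gives $h_K\lesssim h_{K'}$ and
$$
\dist\Big(K',\bigcup\G\Big)\lesssim h_{K'}+\dist\Big(K,\bigcup\G\Big).
$$
The elements marked in building $\C_0$ meet $\bigcup\G$ and have generation less than $i+c_0$. The elements of $\T_0$ satisfy \eqref{geom} trivially. This proves the case $m=0$, and induction gives the claim with $L_{m+1}=C(1+L_m)$.

Let $W$ solve \eqref{source}, and let $W_m\in X_{\C_m}$ be its Galerkin projections. With indicators taken on $\C_m$, set
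$$
a_m^2=\sum_{K\in\C_m\setminus\T}|J_KW_m|^2 .
$$
For $z\in Y_\T$, choose $z_m\in Y_{\C_m}$ by Lemma~\ref{lem:J}(i). The difference $z-z_m$ vanishes on $\G^+\subset\C_m\cap\T$, so $a(W,z-z_m)=0$ by \eqref{source}. Hence
$$
a(W-W_m,z)=-a(W_m,z-z_m)\lesssim a_m\|z\|_Y,
$$
and $\|W-W_m\|_X\lesssim a_m$. Every element of $\C_{m+1}\setminus\T$ is a strict descendant of an element of $\C_m\setminus\T$. Lemma~\ref{lem:J}(ii),(iii) therefore gives
$$
a_{m+1}\le2^{-1/(2n)}a_m+C\|W_{m+1}-W_m\|_X .
$$
By Lemma~\ref{lem:decay}, $a_m\lesssim\varrho^ma_0\lesssim\varrho^m\|W_0\|_X\lesssim\varrho^m|\lambda|$. Using Lemma~\ref{lem:J}(ii),(iii) once more,
$$
\Big(\sum_{K\in\T\setminus\C_m}|J_KW|^2\Big)^{1/2}\le a_m+C\|W-W_m\|_X\lesssim\varrho^m|\lambda| .
$$

Thus $M(\F,\G)\lesssim\varrho^m$ whenever $\F\cap\C_m=\emptyset$. By \eqref{geom}, this holds under the distance hypothesis, and it also holds if $j>i+c_0+m$. Together with $M\lesssim1$, the latter gives $M(\F,\G)\lesssim\varrho^{j-i}$ for $j\ge i$. The whole argument applies to $M^*$ as well, so \eqref{transpose} covers $j<i$.
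\end{proof}

\begin{lemma}[Concentration of the Estimator]\label{lem:conc}
For every $\theta_1<1$ there is $\kappa>0$ with the following property. If $\T\le\Sm$ are in $\TT$ and $\Theta(\Sm)\le\kappa\Theta(\T)$, then some $\N\subset\T$ satisfies
$$
\eta^2(\T,\N)\ge\theta_1\eta^2(\T),\qquad\#\N\lesssim\#(\T\setminus\Sm).
$$
\end{lemma}
\begin{proof}
Let $\R=\T\setminus\Sm$ and $m\ge c_0$. Let $\N$ be the set of all $K\in\T$ for which some $K'\in\R$ satisfies
$$
|\gen K-\gen K'|\le m,\qquad\dist(K,K')\le L_mh_K .
$$
Comparing volumes gives $\#\N\le C(m)\#\R$. Also, $\N$ contains every element touching an element of $\R$.

Put $\F=\T\setminus\N$, and split $\F$ and $\R$ by generation into sets $\F_j$ and $\R_i$. Lemma~\ref{lem:off} gives $M(\F_j,\R_i)\lesssim\varrho^{\max\{|i-j|,m\}}$. By the Schur test,
\begin{equation}\label{schur}
M(\F,\R)\lesssim\sum_{t\in\mathbb Z}\varrho^{\max\{|t|,m\}}\lesssim(m+1)\varrho^m .
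\end{equation}

Apply Lemma~\ref{lem:J}(i), with $X$ and $Y$ exchanged, to write $U_\Sm-U_\T=W+\psi$. Here $W\in X_\T$, $\psi$ vanishes outside $\R$, and
$$
a(\psi,z)=\sum_{K\in\R}(J_K^*z,\lambda_K)\quad(z\in Y_\T),\qquad|\lambda|\lesssim\|U_\Sm-U_\T\|_X\lesssim\eta(\T).
$$
By Galerkin orthogonality, $W$ solves \eqref{source} with $\G=\R$ and source $-\lambda$. On $K\in\F$ and its neighbours we have $U_\T=U_\Sm-W$. Hence $\eta(\T,K)\le\eta(\Sm,K)+|J_KW|$. With \eqref{equiv} and \eqref{schur},
$$
\eta(\T,\F)\le\eta(\Sm)+M(\F,\R)|\lambda|\le C\big(\kappa+(m+1)\varrho^m\big)\eta(\T),
$$
where $C$ does not depend on $m$ or $\kappa$. Choose $m$ and $\kappa$ so that the factor on the right is at most $(1-\theta_1)^{1/2}$.
\end{proof}

\section{Convergence and Instance Optimality of AMFEM}

\subsection{The Standard Loop}
\mbox{}\smallskip

\noindent\textbf{Algorithm 1.} Choose a starting mesh $\T_1\in\TT$, an estimator $\eta$ and $\theta\in(0,1)$. For $l=1,2,\dots$ do the following.
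\begin{description}
\item[Step 1] Compute the discrete solution on $\T_l$.
\item[Step 2] Compute $\eta(\T_l,K)$ for all $K\in\T_l$.
\item[Step 3] Choose $\M_l\subset\T_l$ of minimal cardinality with $\eta^2(\T_l,\M_l)\ge\theta\eta^2(\T_l)$.
\item[Step 4] Set $\T_{l+1}=\refine(\T_l,\M_l)$.
\end{description}

To allow for the perturbation \eqref{perturb}, we analyse a slightly more general marking. For fixed $0<\theta_0\le\theta_1<1$ we require
\begin{equation}\label{marking}
\begin{gathered}
\eta^2(\T_l,\M_l)\ge\theta_0\eta^2(\T_l),\\
\#\M_l\le\#\N\quad\text{for all $\N\subset\T_l$ with }\eta^2(\T_l,\N)\ge\theta_1\eta^2(\T_l).
\end{gathered}
\end{equation}
Step 3 satisfies this with $\theta_0=\theta_1=\theta$.

\begin{theorem}[Convergence and Counting]\label{thm:core}
Consider a stable system and meshes $\T_{l+1}=\refine(\T_l,\M_l)$, $l\ge1$, satisfying \eqref{marking}. There are $C_1\ge1$ and $\varrho\in(0,1)$, independent of the data and of $\T_1$, such that
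\begin{equation}\label{linear}
\Theta(\T_{l+m})\le C_1\varrho^m\Theta(\T_l)\qquad(l\ge1,\ m\ge0),
\end{equation}
and, for every $\T'\in\TT$,
\begin{equation}\label{count}
\sum_{l:\ \Theta(\T_l)>C_1\Theta(\T')}\#\M_l\le C_1|\T'| .
\end{equation}
\end{theorem}
\begin{proof}
Lemma~\ref{lem:J}(ii),(iii) and \eqref{marking} give
$$
\eta(\T_{l+1})\le\big(1-(1-2^{-1/n})\theta_0\big)^{1/2}\eta(\T_l)+C\|U_{\T_{l+1}}-U_{\T_l}\|_X .
$$
So \eqref{linear} follows from \eqref{equiv} and Lemma~\ref{lem:decay}.

Let $\kappa$ be given by Lemma~\ref{lem:conc}, and consider
$$
\Sm_l=\T_l\vee(\T_{l+m}\wedge\T').
$$
By monotonicity, \eqref{meet} and \eqref{linear},
$$
\Theta(\Sm_l)\le\Theta(\T_{l+m}\wedge\T')\le C\big(\varrho^m\Theta(\T_l)+\Theta(\T')\big).
$$
Fix $m\ge1$ with $C\varrho^m\le\kappa/2$. If $\Theta(\T_l)>(2C/\kappa)\Theta(\T')$, then $\Theta(\Sm_l)\le\kappa\Theta(\T_l)$. For such $l$, Lemma~\ref{lem:conc}, \eqref{marking} and (M2) give
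$$
\#\M_l\lesssim\#(\T_l\setminus\Sm_l)\le\#\big(\bis\T'\cap(\bis\T_{l+m}\setminus\bis\T_l)\big).
$$
The sets $\bis\T_l$ increase with $l$. A given simplex therefore lies in $\bis\T_{l+m}\setminus\bis\T_l$ for at most $m$ values of $l$. The sum over $l$ of the right-hand side is thus at most $m|\T'|$. Enlarging $C_1$ proves \eqref{count}.
\end{proof}

\begin{theorem}[Instance Optimality of the Standard Loop]\label{thm:standard}
Let $0\le k\le n$ and $\theta\in(0,1)$, and start Algorithm~1 from $\T_0$. Then linear convergence \eqref{linear} and instance optimality \eqref{IO} hold in each of the following cases.
\begin{itemize}
\item[(a)] The topology is arbitrary, the estimator is $\eta_{\rm en}$, and the error is $e_{\rm en}+\osc$.
\item[(b)] $\fH=\{0\}$, the estimator is $\eta_0$, and the error is $e_{\rm nat}+\osc$.
\item[(c)] The topology is arbitrary, and $u_\T$ is replaced by $\tilde u_\T$ from \eqref{utilde} in the estimator and the error of {\rm(b)}.
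\end{itemize}
More generally, they hold for the estimator and total error of every stable system.
\end{theorem}
\begin{proof}
Case (a) is system (En), and cases (b) and (c) are system (Nat$_0$). By \eqref{equiv}, the stated errors are equivalent to the total errors $\Theta$ of these systems. Theorem~\ref{thm:core} gives linear convergence.

If $\Theta(\T_l)>C_1\Theta(\T')$, the same is true for all earlier indices. Then \eqref{count} and (M4) give $|\T_l|\le C_2|\T'|$. This proves \eqref{IO} with any $C>\max\{C_1,C_2\}$ when $|\T'|\ge1$. For $\T'=\T_0$ it follows from monotonicity.
\end{proof}

\subsection{The Natural Norm with Harmonic Forms}
Case (c) needs the products $\ip{u_\T}{q_i}$ with the exact harmonic forms. The next algorithm uses only discrete quantities and returns the usual solution $(\sigma_\T,u_\T,p_\T)$.

Let ${\rm ADAPT}(\T,\eta,N)$ run Algorithm~1 from $\T$ with the estimator $\eta$. It returns the current mesh $\T_l$ as soon as $\M_l=\emptyset$ or $\#\M_1+\dots+\#\M_l>N$. Thus it carries out at most $N$ markings.

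\smallskip
\noindent\textbf{Algorithm 2.} Choose $\theta\in(0,1)$ and set $\T=\T_0$. For $j=0,1,2,\dots$ do the following.
\begin{description}
\item[Step 1] Replace $\T$ by ${\rm ADAPT}(\T,\mu,2^j)$ and set $w=\min\{1,\mu(\T)\}$.
\item[Step 2] With this $w$ held fixed, replace $\T$ by ${\rm ADAPT}(\T,\eta_w,2^j)$.
\end{description}
If $\fH=\{0\}$, this generates the same meshes as Algorithm~1 with $\eta_0$.

\begin{theorem}[Instance Optimality with Harmonic Forms]\label{thm:harmonic}
Let $0\le k\le n$ and $\theta\in(0,1)$, and let the topology be arbitrary. There is a constant $C$, independent of $f$, such that every mesh $\T$ generated by Algorithm~2 satisfies
$$
e_{\rm nat}(\T)+\E(\T)\le C\min\{\E(\T'):\ \T'\in\TT,\ C|\T'|\le|\T|\}.
$$
Moreover, $e_{\rm nat}$ tends to zero as $j\to\infty$.
\end{theorem}
\begin{proof}
Suppose that the loop inside a call of ADAPT, continued indefinitely, satisfies \eqref{marking} for a stable system. Then the returned mesh $\T$ satisfies
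\begin{equation}\label{budget}
\Theta(\T)\le C_1\Theta(\T')\qquad\text{whenever }C_1|\T'|\le N .
\end{equation}
Indeed, either the estimator vanishes on $\T$, or the marked sets up to and including the one on $\T$ contain more than $N$ elements. In the second case, \eqref{count} and monotonicity give \eqref{budget}.

Step 1 is the standard loop for (Har). Hence, after Step 1 of stage $j$,
\begin{equation}\label{wbound}
w\approx\gamma(\T)\le C_1\gamma(\T')\qquad\text{whenever }C_1|\T'|\le2^j .
\end{equation}
We have $\inf_\TT\gamma=0$, and $\gamma$ does not depend on $f$. So for each $\gamma_0>0$ there is $j_0$, independent of $f$, such that $\gamma(\T)\le\gamma_0$ after Step 1 of every stage $j\ge j_0$.

On all refinements of that mesh, $\gamma\le\gamma_0$ and $\gamma\lesssim w$. Theorem~\ref{thm:nat} shows that $\eta_w$ and $\tilde\eta_w$ vanish together there. When they do not vanish, \eqref{perturb} gives, for each set $\N$ of elements,
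$$
\Big|\frac{\eta_w(\T,\N)}{\eta_w(\T)}-\frac{\tilde\eta_w(\T,\N)}{\tilde\eta_w(\T)}\Big|\le C\gamma_0 .
$$
Fix $\gamma_0$ with $C\gamma_0\le\frac12\min\{\sqrt\theta,1-\sqrt\theta\}$. For $j\ge j_0$, the marking in Step 2 then satisfies \eqref{marking} for (Nat$_w$), with $\theta_0=\theta/4$ and $\theta_1=(1+\sqrt\theta)^2/4$. We may take one constant $C_1$ for (Har) and all (Nat$_w$).

Let $j\ge j_0$ and $2^j\ge C_1|\T'|$. By \eqref{budget} and \eqref{wbound}, the mesh $\T$ at the end of stage $j$ satisfies
\begin{equation}\label{stage}
\E(\T)\lesssim\Theta_w(\T)\le C_1\Theta_w(\T')\lesssim\E(\T').
\end{equation}
The same bound holds on all later meshes, by monotonicity of $\E$.

If $|\T'|\ge1$, the smallest such $j$ has $2^j\lesssim|\T'|$. Fewer than $2^{j+2}$ markings are carried out up to the end of that stage. By (M4), all meshes generated until then have $|\T|\lesssim|\T'|$. Thus \eqref{stage} applies to every generated mesh with $|\T|\ge C|\T'|$, provided $C$ is large. The case $\T'=\T_0$ follows from monotonicity. Finally, $e_{\rm nat}\lesssim\E$ by \eqref{natest}, and convergence follows from \eqref{stage} and $\inf_\TT\E=0$.
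\end{proof}

\begin{remark}\rm
\begin{enumerate}
\item The algorithms do not use $\kappa$, $j_0$ or any other constant from the proofs.
\item If $E+\osc$, $\gamma$ and $\beta$ can be approximated with rates $s_0$, $s_1$ and $s_2$, possibly on different meshes, then (M2) and Theorem~\ref{thm:harmonic} give the rate $\min\{s_0,s_1+s_2\}$.
\item Theorem~\ref{thm:harmonic} compares with $\E(\T')$. We do not claim the same comparison with $e_{\rm nat}(\T')+\osc(\T')$, which may be smaller because of cancellation in the products $\ip u{q_{i,\T'}}$. Theorem~\ref{thm:standard} does compare actual total errors.
\item All results count elements. They assume exact solution of the discrete problems and make no claim about computing time.
\end{enumerate}
\end{remark}

\section{Examples}

\subsection{Scalar and Vector Laplacian}
For $k=0$ and $\Gamma=\partial\Omega$, we have $e_{\rm en}=\|\grad(u-u_\T)\|$, and $\eta_{\rm en}$ is the classical residual estimator. Theorem~\ref{thm:standard} then says that the standard adaptive method with Lagrange elements is instance optimal for every dimension, degree and $\theta\in(0,1)$. The case $k=n$ covers the Raviart--Thomas and Brezzi--Douglas--Marini methods in the $H(\dv)\times L^2$ norm.

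For $n=3$ and $k=1$, write $D_K^2(v)=h_K^2\|\dv v\|_K^2+h_K\|[v\cdot\mathbf n]\|^2_{\partial K\setminus\overline\Gamma}$ and $f_\T=f-\grad\sigma_\T-p_\T$. The indicators of Algorithm~2 are $\mu^2(\T,K)=\sum_iD_K^2(q_{i,\T})$ and
\begin{align*}
\eta_w^2(\T,K)={}&h_K^2\|f_\T-\curl\curl u_\T\|_K^2+h_K\|[\curl u_\T\times\mathbf n]\|^2_{\partial K\setminus\overline\Gamma}\\
&+h_K^2\|\sigma_\T+\dv u_\T\|_K^2+h_K\|[u_\T\cdot\mathbf n]\|^2_{\partial K\setminus\overline\Gamma}\\
&+D_K^2(f_\T)+D_K^2(p_\T)+w^2D_K^2(y_\T).
\end{align*}

\subsection{Sharpness of the Harmonic Term}
Let $A=(-2,2)^2\setminus[-1,1]^2$. Take $\Omega=A$ and $\Gamma=\partial A$ if $n=2$, and $\Omega=A\times(0,1)$ and $\Gamma=\partial A\times(0,1)$ if $n=3$. Let $\T_0$ refine the partition into unit squares or cubes. Let $k=1$, and let $V^0_\T$ be the Lagrange space of any fixed degree at least $8$.

\begin{theorem}[Sharpness]\label{thm:example}
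There is a piecewise polynomial $f$ such that, on every $\T\in\TT$,
$$
E(\T)=\osc(\T)=0,\qquad e_{\rm nat}(\T)\approx\gamma(\T)\beta(\T)>0 .
$$
If $n=3$, then $e_{\rm nat}(\T)\gtrsim(\#\T)^{-4/3}$.
\end{theorem}
\begin{proof}
Let $S(s)=2s-2s^3+s^4$. Put $g(s)=1$ for $|s|\le1$ and $g(s)=S(2-|s|)$ for $1\le|s|\le2$. Then $g\in C^2$ and $g(\pm2)=g''(\pm2)=0$. The function $\varphi=g(x_1)g(x_2)$ equals $1$ on the inner component of $\Gamma$ and $0$ on the outer one, and $\Delta\varphi=0$ on $\Gamma$. Thus $\grad\varphi\in\fZ^1_{\T_0}$ and $\Delta\varphi\in V^0_{\T_0}$.

The space $\fH$ is spanned by $q=\grad\varphi-B\grad\varphi=\grad\psi$. Here $\psi$ is the harmonic function of $(x_1,x_2)$ that equals $\varphi$ on $\partial A$. The space $\fH_\T$ is spanned by $q_\T=\grad\varphi-B_\T\grad\varphi$, and $q_\T-q\in\fB$.

Let $t=(1-x_2^2)^2\mathbf e_1$ where $x_1>1$ and $|x_2|<1$, and let $t=0$ elsewhere. Then $t\in V^1_{\T_0}$, and $\curl t$ is continuous. Integration in $x_1$ shows that $t\perp\fB$ and $\ip t{\grad\varphi}=-16/15$. Define
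$$
u=\grad\varphi+\tfrac{15}{16}\|q\|^2t,\qquad\sigma=-\Delta\varphi,\qquad f=\grad\sigma+\curl\curl u .
$$
Then $\ip uq=\|q\|^2-\|q\|^2=0$. For $n=3$, the field $u$ is horizontal and $\curl u$ is vertical, so the natural conditions hold on the top and bottom. Hence $(\sigma,u,0)$ solves \eqref{mixed}. It lies in the finite element spaces on $\T_0$, and $f$ has piecewise degree at most $5$. Thus $E=\osc=0$.

The discrete solution is $(\sigma,u-H_\T u,0)$, and
$$
\ip u{q_\T}=\|q_\T\|^2-\|q\|^2=\|q_\T-q\|^2 .
$$
Therefore $e_{\rm nat}=\|q_\T-q\|^2/\|q_\T\|$. Since $Bu=B\grad\varphi$, we have $\beta=\|q_\T-q\|\approx\gamma$. Also $\|q_\T\|\approx1$, so $e_{\rm nat}\approx\gamma\beta$.

In polar coordinates $(\rho,\vartheta)$ at the reentrant corner $(1,1)$, separation of variables gives
$$
q=-c\,\grad\big(\rho^{2/3}\sin(2\vartheta/3)\big)+O(\rho^{1/3}).
$$
Here $c>0$, because $1-\psi>0$ in $A$. So $q$ is unbounded and $q\ne q_\T$.

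For $n=3$, let $\mathcal K$ be the set of elements of $\T$ with an edge on $\{(1,1)\}\times[0,1]$. For $K\in\mathcal K$, the squared $L^2(K)$ distance of the leading term from the polynomials of degree at most $r$ is $\gtrsim h_K^{7/3}$. This follows by scaling, since the rescaled simplices lie in a compact family and the leading term is unbounded on each member. The remainder has squared norm $O(h_K^{11/3})$. Hence $\|q-q_\T\|_K^2\gtrsim h_K^{7/3}$ for small $h_K$. The same bound holds for the finitely many larger simplices occurring in $\TT$, because $q$ is not a polynomial on any of them. Since $\sum_{K\in\mathcal K}h_K\gtrsim1$, H\"older's inequality gives
$$
e_{\rm nat}(\T)\gtrsim\sum_{K\in\mathcal K}h_K^{7/3}\gtrsim(\#\T)^{-4/3}.\qedhere
$$
\end{proof}

Thus, with harmonic forms, no refinement strategy makes the usual mixed solution optimal with respect to the best approximation of $(\sigma,u,p)$ alone. By Theorem~\ref{thm:standard}(c), the loss comes entirely from normalizing $u_\T$ against $\fH_\T$ instead of $\fH$.

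\end{document}
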